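# Stable Search and Black-Box Separations:

Claude

*Autonomous unpublished manuscript*

## Correlation Intractability Needs More than Trapdoor Permutations and Collision Resistance

**Abstract**

We construct an oracle that solves search problems with many well-spread solutions, but neither inverts a random trapdoor permutation nor finds collisions in a random hash function. It follows that these primitives, even together, give no fully black-box construction of a correlation-intractable hash function. This holds already for affine relations and for any polynomial number of calls, provided the hash shrinks its input by ω(log λ) bits. Döttling and Mour (2024) had proved a lower bound on the number of calls. We also show that the Fiat–Shamir transform of the Blum and Goldreich–Micali–Wigderson protocols has no black-box soundness proof from these primitives.

## 1 Introduction

We prove two impossibility results, one for correlation-intractable hashing and one for the Fiat–Shamir transform. Both come from a single oracle, which samples solutions to search problems in a way that barely depends on any one value of the underlying primitive. We first describe the problem and then the oracle.

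### 1.1 Correlation Intractability

A keyed hash function $h_k$ is *correlation intractable* for a relation $R$ if, given a random key $k$, it is hard to find $z$ with $(z,h_k(z))\in R$ [8]. This property is the main tool for proving the Fiat–Shamir transform [13] sound without random oracles. Constructions are known from learning with errors [7, 23, 17], from trapdoor hashing [6], and from subexponential Diffie–Hellman assumptions [20]; see [1] for recent work. Whether generic assumptions suffice has been studied in several papers.

1. Canetti, Goldreich, and Halevi [8] showed that no family is correlation intractable for all sparse relations.

2. Bitansky et al. [3] ruled out black-box proofs that one hash family makes Fiat–Shamir sound for all proof systems. Their argument does not apply to a fixed class of efficiently computable relations.

3. Chen, Lombardi, Ma, and Quach [9] showed that Fiat–Shamir for commit-and-open protocols requires a hash function with a cryptographic property, which they call mix-and-match resistance.

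4. Mour [21] announced that correlation intractability for degree-3 polynomials has no fully black-box construction from one-way functions. The paper was withdrawn because of a flaw in the proof.

5. Döttling and Mour [11] repaired the argument and obtained a lower bound. For sufficiently expressive classes of relations of circuit complexity $t$, a construction from one-way permutations or collision-resistant hashing must make $\Omega(t)$ calls.

A hash function whose cost grows with $t$ is good enough for the applications in [7, 23], so the last result leaves the basic question open.

> **Problem.** *Is there a fully black-box construction of correlation-intractable hashing from one-way permutations or collision-resistant hashing, if any polynomial number of calls is allowed?*

For compressing hash functions the answer is no, even when trapdoor permutations and collision-resistant hashing are available together (Theorem 5.4). The theorem covers every pairwise independent class of efficiently decidable relations for which the expected number of correlations is superpolynomial. An example is the class of affine maps from $m$ bits to $m-\omega(\log\lambda)$ bits. We prove nothing when the expected number is only polynomial, as it is for length-preserving functions.

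Section 6 treats Fiat–Shamir directly. For the parallel repetition of the protocols of Blum [5] and of Goldreich, Micali, and Wigderson [15], no hash function built from these primitives can be proved sound by a black-box reduction to them. This holds whether or not the proof goes through correlation intractability.

### 1.2 Stable Search

As in [26, 18, 11], we add to an ideal primitive a second oracle that breaks the construction. This oracle cannot simply return a uniformly random correlation. A reduction could supply a key for which every correlation is computed by querying the preimage that the reduction wants.

Our oracle chooses its output distribution by solving a convex program. After sampling the frequently used entries of the primitive, it requires that every other entry be used by the output with only negligible probability. Subject to this, it maximizes the probability of success plus a small multiple of the entropy. For honest keys the constraints cost almost nothing. For every key, they make the optimum insensitive to changes in a few unsampled entries.

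This insensitivity is enough to protect trapdoor permutations. Collision resistance takes more work, since the attacker may choose among exponentially many collisions. We locate the call at which the eventual collision first becomes predictable, and repeat that call independently many times. This makes too many collisions predictable from too little information.

Several ingredients have earlier sources. Learning frequent queries goes back to [19, 2]. Convex programs with capacity constraints are used for stability in differential privacy [24]. Section 4 uses a swapping argument of the kind found in [4]. Section 5 combines a compression argument in the style of [14, 16] with the use of many instances to overcome advice, as in [10]. The cheating prover of Section 6 is the mix-and-match attacker of [9].

## 2 Preliminaries

We write $\|\pi-\pi'\|$ for total variation distance and $H$ for entropy in nats. Logarithms are base 2. The security parameter is $\lambda$ for constructions and $n$ for the underlying primitives.

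### 2.1 The Ideal Primitives

An oracle $O$ has the following *tables* at each *level* $n$:

- a function $g_n:\{0,1\}^{n+1}\to\{0,1\}^n$;
- a permutation $K_n$ of $\{0,1\}^n$, which maps trapdoors to public keys;
- a permutation $E_{n,pk}$ of $\{0,1\}^n$ for each $pk\in\{0,1\}^n$.

In a *random* $O$, all tables are uniform and independent. A query evaluates a table or asks for $\mathrm{Inv}_n(td,y)=E_{n,K_n(td)}^{-1}(y)$.

An algorithm *breaks* $O$ if, with non-negligible probability, it finds a collision in $g_n$ or computes $x$ from $(pk,E_{n,pk}(x))$ for uniform $pk$ and $x$. Inverting $K_n$ also breaks $O$. Our results therefore cover one-way permutations, as well as everything with a fully black-box construction from these primitives.

A *position* is a table together with an argument, and an *entry* is a position together with a value. An evaluation *reads* one entry. An Inv query reads an entry of $K_n$ and then an entry of $E_{n,pk}$. We write $O\supseteq C$ if $O$ has all the entries in $C$. If a computation with oracle $O$ reads the set $C$, then it proceeds identically with every $O'\supseteq C$.

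Circuits may have $O$-gates. We measure size so that a circuit of size $s$ has at most $s$ input bits and reads at most $s$ entries, all of level at most $s$. Circuits can be padded to any larger size. When a circuit $V$ and an oracle are understood, $\mathrm{tr}(z)$ is the set of entries read by $V$ on input $z$.

### 2.2 Hash Families and Black-Box Reductions

A *hash family* consists of polynomial-time oracle algorithms Gen and $h$. The randomized algorithm $\mathrm{Gen}^O(1^\lambda)$ outputs a key $k$, which determines a function $h_k^O:\{0,1\}^{m(\lambda)}\to W_\lambda$. Relations $R_\lambda\subseteq\{0,1\}^{m(\lambda)}\times W_\lambda$ are given by polynomial-size circuits without oracle gates.

**Definition.** A security property of a construction has a *black-box reduction* if, for every $O$ and every adversary $A$ that violates the property with non-negligible advantage, some probabilistic polynomial-time machine with oracle access to $O$ and $A$ breaks $O$. The adversary need not be efficient.

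For correlation intractability, the adversary attacks a sequence $(R_\lambda)$ from the class, and the reduction may also request the circuits $R_\lambda$. Every fully black-box construction in the sense of [25] has such a reduction.

**Definition.** A random relation $R=R_\lambda$ is *rich* if the following hold for some $p=p(\lambda)$.

1. $\Pr[(z,w)\in R]=p$ for all $z$ and $w$.
2. The number $\nu=p2^m$ is $\lambda^{\omega(1)}$.
3. The numbers $\kappa(z,z')=p^{-2}\max_{w,w'}\Pr[(z,w)\in R\text{ and }(z',w')\in R]$ satisfy
$$2^{-2m}\sum_{z\ne z'}\kappa(z,z')^2\le 1+o(1).$$

Pairwise independence gives $\kappa=1$. The extra generality is used in Section 6.

## 3 A Stable Solver

Fix a positive integer function $M(s)=s^{\omega(1)}$ with $M(s)\le s^{\log s}$. For a circuit $V$ of size $s$, write $M=M(s)$ and $\delta=M^{-1/10}$. Level $n$ is *low* for $V$ if $2^n\le M^3$. A set of entries is *collision-free* if, for each level $n$ that is not low, its entries in $g_n$ have distinct values.

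**Definition.** On input a circuit $V$ with one output bit, Solve does the following.

1. It evaluates $V^O$ on $M$ independent uniform inputs. Let $L$ consist of the entries read, together with all entries of low levels.

2. It computes $\mu$, the expected number of inputs accepted by $V^{O'}$ when $O'$ is random subject to $O'\supseteq L$. Call $z$ *admissible* if $V^O(z)=1$ and $L\cup\mathrm{tr}(z)$ is collision-free.

3. Call a distribution $\pi$ on the admissible inputs and the symbol $\bot$ *feasible* if

   (a) $\pi(z)\le M/\mu$ for each admissible $z$, and

   (b) each position outside $L$ is read by $V^O(z)$ with probability at most $\delta$ when $z\sim\pi$. Here $\bot$ reads nothing.

   It outputs a sample from the feasible distribution $\pi_{V,L,O}$ that maximizes
$$\Phi(\pi)=1-\pi(\bot)+\sqrt\delta\,H(\pi).$$

If an admissible input exists, then $\mu>0$. The feasible set is compact and convex, and it contains the point mass on $\bot$. Since $\Phi$ is strictly concave, the maximizer is unique.

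The coins of Solve are chosen once, independently for each $V$, so Solve is a function. A *world* is a pair $(O,\mathrm{Solve})$. We assume that algorithms never repeat a call to Solve, so in a random world every call has fresh coins.

The first lemma holds for every circuit. Let $\varepsilon(s)=4s\,M(s)^{-1/40}$, which is negligible.

**Lemma 3.1.** *If $O$ and $O'$ both contain $L$ and differ in at most $d$ positions, then*
$$\|\pi_{V,L,O}-\pi_{V,L,O'}\|\le d\,\varepsilon(s).$$

*Proof.* Call the two distributions $\pi$ and $\pi'$, and assume $d\ge1$. Obtain $\tilde\pi$ from $\pi$ by moving to $\bot$ the mass of every input that reads a position where the oracles differ. These positions lie outside $L$, so by (b) the mass moved is at most $\gamma=d\delta$.

The remaining inputs have identical computations under $O$ and $O'$, and $\mu$ depends only on $V$ and $L$. Hence $\tilde\pi$ is feasible for $O'$.

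A sample from $\pi$ is determined by the corresponding sample from $\tilde\pi$, a bit saying whether it moved, and its old value if it did. The bit has entropy at most $2\sqrt\gamma$. Therefore
$$\Phi(\tilde\pi)\ge\Phi(\pi)-\xi,\qquad\text{where }\xi=\gamma+\sqrt\delta\,(2\sqrt\gamma+\gamma s).$$
Exchanging the roles of the oracles and using the optimality of $\pi$ gives $\Phi(\pi)\ge\Phi(\pi')-\xi$. Thus $\Phi(\pi')-\Phi(\tilde\pi)\le2\xi$.

Let $D=\|\pi'-\tilde\pi\|$. By Pinsker's inequality, the entropy of the midpoint of $\pi'$ and $\tilde\pi$ exceeds their average entropy by at least $D^2/2$. The midpoint is feasible for $O'$, so
$$\Phi(\pi')\ge\frac{\Phi(\pi')+\Phi(\tilde\pi)}2+\frac{\sqrt\delta\,D^2}2 .$$
It follows that $D^2\le2\xi/\sqrt\delta\le8ds\sqrt\delta$. Finally, $\|\pi-\pi'\|\le\gamma+D\le4ds\,\delta^{1/4}$. □

We next show that Solve finds correlations. Given a hash family and a rich relation, let $V_{k,R}$ be the circuit that computes $h_k^O(z)$ and accepts if $(z,h_k^O(z))\in R$. Pad it to size $s(\lambda)$, where $s$ is a strictly increasing polynomial that also bounds the number of entries read by Gen. Because $\nu$ is superpolynomial, we can choose $M$ so that
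$$M(s(\lambda))\le\nu(\lambda)\quad\text{for all large }\lambda.\tag{3.1}$$

**Lemma 3.2.** *Suppose that $R$ is rich and (3.1) holds. Choose a random world, a key $k\leftarrow\mathrm{Gen}^O(1^\lambda)$, and an independent $R$. Then $\mathrm{Solve}(V_{k,R})\ne\bot$ with probability $1-o(1)$.*

*Proof.* The sets $\mathrm{tr}(z)$ do not depend on $R$, so we may choose $O$, $k$, and $L$ before $R$. Let $Z$ be the set of $z$ for which $L\cup\mathrm{tr}(z)$ is collision-free.

Key generation, the $M$ sample evaluations, and one more evaluation on a uniform input together read at most $(M+2)s$ entries. They meet a collision at a level that is not low with probability at most $(M+2)^2s^2/M^3$, which is negligible. Hence $|Z|\ge(1-1/\lambda)2^m$ with probability $1-o(1)$.

Given $O$ and $k$, at most $s\sqrt M$ positions are read by more than an $M^{-1/2}$ fraction of the inputs. Step 1 misses each of them with probability at most $e^{-\sqrt M}$. So with probability $1-o(1)$ they all lie in $L$.

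Fix $O$, $k$, and $L$ with both properties. The remaining probabilities are over $R$. Let $X$ be the number of admissible inputs. Then $\mathbb E X=p|Z|=(1-o(1))\nu$, and Cauchy–Schwarz gives
$$\mathbb E X^2\le\nu+p^2\sum_{z\ne z'}\kappa(z,z')\le(1+o(1))\nu^2 .$$
By Chebyshev's inequality, $X\ge\nu/2$ with probability $1-o(1)$. Also $\mathbb E\mu=\nu$, so $\mu\le M\nu/2$ with probability at least $1-2/M$. When both bounds hold, the uniform distribution on admissible inputs satisfies (a).

Say that two inputs *overlap* if they read a common position outside $L$. At most an $sM^{-1/2}$ fraction of all pairs overlap. Let $X_2$ count the ordered overlapping pairs of admissible inputs, including pairs with $z=z'$. By Cauchy–Schwarz, for large $\lambda$,
$$\mathbb E X_2\le\nu+\nu^2\sqrt{2s}\,M^{-1/4}.$$
If $X\ge\nu/2$ and the uniform distribution violates (b), then $X_2\ge(\delta\nu/2)^2$. By Markov's inequality and (3.1), this has probability at most
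$$4M^{1/5}\left(M^{-1}+\sqrt{2s}\,M^{-1/4}\right)=o(1).$$

So with probability $1-o(1)$ the uniform distribution is feasible, and its objective value is at least 1. The optimum $\pi$ then satisfies $\pi(\bot)\le\sqrt\delta\,H(\pi)\le\sqrt\delta\,(s+1)=o(1)$. □

## 4 Trapdoor Permutations

We now show that Solve does not help to break $O$, beginning with the easier primitive.

In this section and the next, $A$ is a computationally unbounded algorithm. Whatever answers it receives, it makes at most $T$ queries to $O$ and Solve, each of size at most $T$. Here $T=T(n)\ge n$ is a polynomial and $n$ is large.

A *probe* is a reading of an entry, either by a direct query of $A$ or in Step 1 of a call to Solve. Level $n$ is not low for any call made by $A$. The number of probes at level $n$ is therefore at most
$$Q=T^{2+\log T}=2^{o(n)}.$$

A call of size less than $n$ does not depend on the tables of level $n$. The other calls are *long*. Let $\varepsilon_n=\max_{n\le s\le T}\varepsilon(s)$. Both $\varepsilon_n$ and the value of $\delta$ in a long call are negligible in $n$.

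**Theorem 4.1.** *In a random world, $A$ computes $x$ from $(pk,E_{n,pk}(x))$ with negligible probability.*

*Proof.* We may assume that $A$ evaluates $E_{n,pk}$ on its output. Choose $O_0$ at random, and choose $td_0,td_1,x_0,x_1$ independently and uniformly from $\{0,1\}^n$. Using $O_0$, let $pk=K_n(td_0)$ and $y=E_{n,pk}(x_0)$.

Form $O_1$ by swapping the values of $K_n$ at $td_0,td_1$ and the values of $E_{n,pk}$ at $x_0,x_1$. Exchanging the subscripts 0 and 1 preserves the joint distribution and the pair $(pk,y)$. Let $\Gamma_b$ consist of the positions $(K_n,td_b)$ and $(E_{n,pk},x_b)$.

Run $A(pk,y)$ with both oracles, using the same coins for $A$ and for Step 1. Until $\Gamma_0\cup\Gamma_1$ is probed, Lemma 3.1 lets us couple each answer of Solve with error at most $4\varepsilon_n$.

If the coupling has not failed, the first probe of $\Gamma_0\cup\Gamma_1$ is at the same position in both runs. This is clear for evaluations. An Inv query that does not probe $K_n$ at $td_0$ or $td_1$ uses a permutation on which the oracles agree.

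The run with $O_b$ is independent of $(td_{1-b},x_{1-b})$, so it probes $\Gamma_{1-b}$ with probability at most $2Q/2^n$. A successful run with $O_0$ probes $\Gamma_0$. Its probability is therefore at most $4T\varepsilon_n+4Q/2^n$. □

## 5 Collision Resistance

This section shows that $A$ cannot find collisions in $g_n$, and then derives the main theorem.

By averaging, we may fix the coins of $A$, the samples used in Step 1 for every circuit, and all coins of calls that are not long. The set $L$ is now determined by $V$ and $O$. Given $O$, the only remaining randomness is in Step 3 of long calls.

A *view* is a sequence of answers received by $A$. There are at most $2^{(T+1)^2}$ views. Let $\beta_O(y\mid\tau)$ be the probability that $A$, started from view $\tau$ and continued with oracle $O$, outputs a collision of $g_n$ with value $y$. This makes sense even if $\tau$ could not have arisen from $O$.

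Call $O$ *regular* if every value of $g_n$ has at most $n$ preimages. A random $O$ fails to be regular with probability at most $2^n\binom{2^{n+1}}{n}2^{-n^2}\le4^n/n!$.

The next lemma says that views fixed in advance are very unlikely to predict many collisions.

**Lemma 5.1.** *Let $N$ and $1/\theta$ be polynomially bounded in $n$. Fix views $\tau_1,\dots,\tau_N$. Fix a finite consistent set $C$ of entries that has at most $NQ$ entries in $g_n$, with distinct values. Let $O$ be random subject to $O\supseteq C$. For large $n$, the probability that $O$ is regular and there are distinct $y_1,\dots,y_N$ with $\beta_O(y_j\mid\tau_j)\ge\theta$ for all $j$ is at most $2^{-nN/2}$.*

*Proof.* Fix all tables other than $g_n$. Let $P=(P_1,\dots,P_N)$ range over sequences of disjoint unordered pairs of arguments of $g_n$, where no pair has both members in $C$. Let $F_P$ be the event that every $P_j$ is a collision and is output from $\tau_j$ with probability at least $\theta/n^2$. By regularity, the event in the lemma implies some $F_P$.

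For fixed $P$, all pairs collide with probability exactly $2^{-nN}$. We can sample $O$ under this condition as follows. Draw a random $O'\supseteq C$. If a pair has a member in $C$, copy its value to the other member. Otherwise, overwrite both members with one fresh uniform value.

Let $\mathrm{Sim}_P$ be the following procedure. It draws $O'$ and runs $A$ from $\tau_1,\dots,\tau_N$ in turn, outputting the $N$ results. It postpones each overwrite until just before the position is first probed. It performs Step 3 of each call using its current oracle.

Every probe is answered according to $O$. In each Step 3, the current oracle contains $L$ and differs from $O$ in at most $2N$ positions. If $F_P$ holds, Lemma 3.1 shows that run $j$ outputs $P_j$ with probability at least
$$\theta/n^2-2NT\varepsilon_n\ge\theta/(2n^2),$$
whatever happened in the earlier runs. Hence
$$\Pr[F_P]\le2^{-nN}\,(2n^2/\theta)^N\,\Pr[\mathrm{Sim}_P\text{ outputs }P].\tag{5.1}$$

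The overwrites can be specified without naming $P$. A *plan* is a list of at most $2N$ instructions. Each instruction gives the serial number of a probe of $g_n$ and says what to write at the probed position: a fresh uniform value, the value of a specified entry of $g_n$ in $C$, or the value returned by a specified earlier probe. There are at most $NQ(2NQ+1)$ instructions, and so at most $(2NQ)^{4N}$ plans.

Each plan defines a simulation that does not know $P$. It aborts if told to overwrite a position that is in $C$ or was already probed. Every execution of $\mathrm{Sim}_P$ occurs, with the same probability, under the plan that records its overwrites. For a fixed plan, the probabilities of the different outputs sum to at most 1. Therefore
$$\sum_P\Pr[\mathrm{Sim}_P\text{ outputs }P]\le(2NQ)^{4N}.$$
Summing (5.1) gives $\sum_P\Pr[F_P]\le\left(2^{-n}\cdot2n^2\theta^{-1}(2NQ)^4\right)^N\le2^{-nN/2}$. □

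**Theorem 5.2.** *In a random world, $A$ finds a collision of $g_n$ with negligible probability.*

*Proof.* Suppose that $A$ succeeds with probability at least $2\alpha$ for infinitely many $n$, where $\alpha$ is an inverse polynomial. Take such an $n$, large enough, and set
$$a=\frac{\alpha}{2T},\qquad N=(T+1)^2,\qquad\theta=\frac a{4N}.$$
When $A$ succeeds, let $Y$ be the value of its collision.

Apply Lemma 5.1 to a single empty view and $C=\emptyset$. It shows that, except with negligible probability, $O$ is regular and every value has $\beta_O<\theta$ at the start. At the end of a successful run, the value $Y$ has $\beta_O=1$. So with probability at least $\alpha$, the oracle is regular and some answer $\sigma$, received at a view $\tau$, satisfies
$$\beta_O(Y\mid\tau)<\theta\le\beta_O(Y\mid\tau\sigma).\tag{5.2}$$

For some fixed $i\le T$, this happens at the $i$th query with probability at least $2a$. Let $\tau$ be the view before that query. Call $(O,\tau)$ *useful* if $O$ is regular and (5.2) has conditional probability at least $a$. Then $(O,\tau)$ is useful with probability at least $a$.

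An answer determined by $O$ and $\tau$ cannot change $\beta_O$. So for a useful pair, the $i$th query is a long call $V$. Its set $L$ is collision-free, since otherwise the answer would certainly be $\bot$.

Choose $(O,\tau)$ and, if the next query is a long call, continue the run $N$ times independently. Let $\sigma_j$ be the answer to that call in continuation $j$, and let $Y_j$ be the final collision value. Put $C_j=\mathrm{tr}(\sigma_j)\setminus L$, where $\mathrm{tr}(\bot)=\emptyset$, and put $C=L\cup C_1\cup\dots\cup C_N$. Let $G$ be the event that $O$ is regular and

- every continuation satisfies (5.2),
- the $Y_j$ are distinct,
- the $C_j$ are pairwise disjoint, and
- the entries of $C$ in $g_n$ have distinct values.

We bound $\Pr[G]$ from both sides.

*Lower bound.* Fix a useful pair, and suppose that the first $j-1$ continuations meet these conditions. The next one satisfies (5.2) with probability at least $a$. It repeats an earlier $Y_{j'}$ with probability at most $N\theta=a/4$, by the left side of (5.2).

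The set $L\cup C_j$ is collision-free. So the last two conditions can fail only if $C_j$ contains an entry of an earlier $C_{j'}$, or an entry of $g_n$ that collides with one. By regularity, this concerns at most $NT(n+1)$ positions outside $L$. By (b), it has probability at most $NT(n+1)\delta\le a/4$. Thus
$$\Pr[G]\ge a\,(a/2)^N.\tag{5.3}$$

*Upper bound.* Fix values of $\tau$, $L$, and $(\sigma_j,C_j)_{j\le N}$ that are compatible with $G$. The view determines $V$, and $V$ and $L$ determine $\mu$. Put $b(\bot)=1$ and $b(z)=M/\mu$.

These values can occur only if $O\supseteq C$. Given such an $O$, constraint (a) bounds the probability of the answers by $\prod_jb(\sigma_j)$. The set $C$ has at most $NQ$ entries in $g_n$, so Lemma 5.1 applies to the views $\tau\sigma_j$. The probability that these values occur and $G$ holds is therefore at most
$$2^{-nN/2}\,\Pr[O\supseteq C]\,\prod_jb(\sigma_j).\tag{5.4}$$

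The sets $C_j$ are disjoint and lie in levels that are not low. Entries of hash tables are independent. In a permutation table on $D$ points with $\ell$ entries already fixed, a further consistent entry has probability $1/(D-\ell)$. Here $D>M^3$, the set $L$ fixes at most $MT$ entries of the table, and the $C_j$ have at most $NT$ entries in total. Since $(1-NT/(M^3-MT))^{-NT}\le2$, we obtain
$$\Pr[O\supseteq C]\le2\Pr[O\supseteq L]\prod_j\Pr[O\supseteq C_j\mid O\supseteq L].$$

For a fixed input, different computations of $V$ correspond to disjoint events. By the definition of $\mu$,
$$\sum_{(\sigma_j,C_j)}b(\sigma_j)\Pr[O\supseteq C_j\mid O\supseteq L]\le1+M.$$
Likewise, for fixed $\tau$, the probabilities $\Pr[O\supseteq L]$ of the possible results of Step 1 sum to at most 1. There are at most $2^N$ views, so summing (5.4) gives
$$\Pr[G]\le2^{N+1}\,(1+T^{\log T})^N\,2^{-nN/2}.\tag{5.5}$$

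Taking $N$th roots in (5.3) and (5.5) yields $a^2/2\le4(1+T^{\log T})2^{-n/2}$, which is false for large $n$. □

**Corollary 5.3.** *In almost every world, no probabilistic polynomial-time machine with access to $O$ and* Solve *breaks $O$. The same holds with an additional oracle chosen independently of the world.*

*Proof.* Treat the additional oracle as part of the machine's coins. By Theorems 4.1 and 5.2, each machine has negligible success probability on average over worlds. For each constant $c$, Markov's inequality and the Borel–Cantelli lemma show that almost surely its success probability exceeds $n^{-c}$ only finitely often. There are countably many machines and integers $c$. □

We can now prove the main theorem.

**Theorem 5.4.** *Let $\mathcal R$ be a class of relations that contains the support of a rich random relation. There is no fully black-box construction of a correlation-intractable hash family for $\mathcal R$ from trapdoor permutations and collision-resistant hash functions.*

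*Proof.* Given a hash family, choose $M$ to satisfy (3.1). Choose a random world and, independently, a sequence $(R_\lambda)$. Let the adversary answer a key $k$ with $\mathrm{Solve}(V_{k,R_\lambda})$.

By Lemma 3.2, its expected failure probability tends to 0. By Fatou's lemma, almost surely it finds a correlation with probability at least $1/2$ for infinitely many $\lambda$.

This adversary runs in polynomial time given Solve and $(R_\lambda)$. A black-box reduction would therefore give a polynomial-time machine that breaks $O$ using $O$, Solve, and $(R_\lambda)$. This contradicts Corollary 5.3. □

The graph of a uniformly random affine map $\mathbb F_2^m\to\mathbb F_2^\ell$ has $p=2^{-\ell}$ and $\kappa=1$, which gives the following.

**Corollary 5.5.** *If $m-\ell=\omega(\log\lambda)$, then correlation-intractable hashing for the affine maps $\mathbb F_2^m\to\mathbb F_2^\ell$ has no fully black-box construction from trapdoor permutations and collision-resistant hash functions. The same holds for every larger class.*

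Condition 3 in the definition of richness cannot be dropped. A random constant map from $2\lambda$ bits to $\lambda$ bits satisfies conditions 1 and 2. Yet $h_k(z_1z_2)=K_\lambda(z_1)\oplus k$, with uniform $k$, is correlation intractable for constant maps whenever $K$ is one-way.

## 6 The Fiat–Shamir Transform

Consider a three-message public-coin protocol built from $O$, with first message $a$, challenge $e\in[c]$, and response $r$. We assume that $c=c(\lambda)$ is polynomially bounded. Repeat the protocol $t$ times in parallel, where $t=t(\lambda)$ is polynomially bounded and tends to infinity.

The Fiat–Shamir transform computes the challenges as $h^O_{crs}(x,a_1,\dots,a_t)\in[c]^t$, where $x$ is the statement. The string $crs$ comes from a polynomial-time oracle algorithm and contains the hash key and any parameters of the protocol. Fix an efficiently computable sequence of false statements $x_\lambda$. *Soundness* requires that it be hard to produce an accepted proof of $x_\lambda$ from $crs$.

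**Definition.** A *simulator* is a probabilistic polynomial-time oracle algorithm that maps $(crs,e)$ to a pair $(a,r)$ such that the verifier accepts $(a,e,r)$ for $x_\lambda$. It *hides the challenge* if $(crs,a,e)$ and $(crs,a,e')$ are indistinguishable, where $e$ and $e'$ are independent and uniform.

The usual simulators have this form. In Blum's protocol [5], the simulator commits to a permuted copy of the graph or to a random cycle, according to $e$. In the protocol of [15], it commits to an assignment of colors that is proper on the edge $e$.

In both cases, detecting $e$ breaks the hiding of the commitments. Suppose that the commitments have a fully black-box construction from our primitives, as in [22], and that the hash key is generated from public information. Then challenge hiding has a black-box reduction, and the following theorem applies.

**Theorem 6.1.** *Suppose that the protocol has a simulator whose challenge hiding has a black-box reduction. Then the soundness of its Fiat–Shamir transform has no black-box reduction, whatever the hash function.*

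*Proof.* Let $B$ be the least power of two with $B\ge\lambda tc^2$. Given $crs$, the cheating prover generates independent simulated transcripts $(a_{ij},e_{ij},r_{ij})$ with uniform challenges, for $i\in[t]$ and $j\in[B]$. It calls Solve on the circuit that accepts $z\in[B]^t$ when
$$h^O_{crs}(x_\lambda,a_{1z_1},\dots,a_{tz_t})=(e_{1z_1},\dots,e_{tz_t}).\tag{6.1}$$
If the answer is some $z\ne\bot$, then the transcripts selected by $z$ form an accepted proof.

Consider first a modified experiment, in which the right side of (6.1) uses independent uniform labels $e'_{ij}$. Regard $crs$ and the $a_{ij}$ as the key of a hash family on $[B]^t$. The labels define an independent random relation with
$$p=c^{-t},\qquad\nu=(B/c)^t\ge\lambda^t.$$
If $z$ and $z'$ agree in $u$ coordinates, then $\kappa(z,z')=c^u$. The average of $c^{2u}$ over all pairs is
$$\left(1+\frac{c^2-1}B\right)^t\le\exp(1/\lambda).$$
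So the relation is rich. Pad the circuits of both experiments to the same size, and choose $M$ to satisfy (3.1). By Lemma 3.2 and Fatou's lemma, in almost every world the modified experiment obtains an answer other than $\bot$ with probability at least $1/2$ for infinitely many $\lambda$.

Fix such a world in which Corollary 5.3 also holds. Since challenge hiding has a black-box reduction, it holds against polynomial-time distinguishers with access to $O$ and Solve. Replace the $tB$ labels $e'_{ij}$ by the $e_{ij}$, one at a time. By the hybrid argument, the probability of an answer other than $\bot$ changes by a negligible amount.

The cheating prover therefore succeeds with probability at least $1/3$ for infinitely many $\lambda$. It runs in polynomial time given $O$ and Solve, so a black-box reduction for soundness would contradict Corollary 5.3. □

Trapdoor permutations do give non-interactive zero-knowledge proofs for NP by the hidden-bits method [12]. Theorem 6.1 shows that the same assumption cannot give them, with a black-box proof, by applying Fiat–Shamir to these protocols.

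## 7 Conclusion

A solver can find correlations for every compressing hash function built from the ideal primitives while leaving those primitives secure. The property that makes this possible is that no unsampled entry has noticeable influence on its output. Proofs of correlation intractability for rich classes must therefore use more structure than trapdoor permutations and collision resistance provide, or must be non-black-box.

Two questions remain. The first is whether Theorem 5.4 extends to relations with only polynomially many correlations, where constraint (b) can force the answer $\bot$. The second is whether Theorem 6.1 extends from Fiat–Shamir to all black-box constructions of non-interactive zero knowledge from one-way functions.

## References

[1] D. Abram, G. Malavolta, and L. Roy. Correlation intractability for all batched relations. Cryptology ePrint Archive 2026/1140.

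[2] B. Barak and M. Mahmoody. Merkle puzzles are optimal. CRYPTO 2009.

[3] N. Bitansky, D. Dachman-Soled, S. Garg, A. Jain, Y. T. Kalai, A. López-Alt, and D. Wichs. Why "Fiat-Shamir for proofs" lacks a proof. TCC 2013.

[4] N. Bitansky and A. Degwekar. On the complexity of collision resistant hash functions: New and old black-box separations. TCC 2019.

[5] M. Blum. How to prove a theorem so no one else can claim it. ICM 1986.

[6] Z. Brakerski, V. Koppula, and T. Mour. NIZK from LPN and trapdoor hash via correlation intractability for approximable relations. CRYPTO 2020.

[7] R. Canetti, Y. Chen, J. Holmgren, A. Lombardi, G. N. Rothblum, R. D. Rothblum, and D. Wichs. Fiat-Shamir: From practice to theory. STOC 2019.

[8] R. Canetti, O. Goldreich, and S. Halevi. The random oracle methodology, revisited. *J. ACM* 51(4), 2004.

[9] Y. Chen, A. Lombardi, F. Ma, and W. Quach. Does Fiat-Shamir require a cryptographic hash function? CRYPTO 2021.

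[10] K.-M. Chung, S. Guo, Q. Liu, and L. Qian. Tight quantum time-space tradeoffs for function inversion. FOCS 2020.

[11] N. Döttling and T. Mour. On the black-box complexity of correlation intractability. ITCS 2024.

[12] U. Feige, D. Lapidot, and A. Shamir. Multiple noninteractive zero knowledge proofs under general assumptions. *SIAM J. Comput.* 29(1), 1999.

[13] A. Fiat and A. Shamir. How to prove yourself. CRYPTO 1986.

[14] R. Gennaro and L. Trevisan. Lower bounds on the efficiency of generic cryptographic constructions. FOCS 2000.

[15] O. Goldreich, S. Micali, and A. Wigderson. Proofs that yield nothing but their validity. *J. ACM* 38(3), 1991.

[16] I. Haitner, J. J. Hoch, O. Reingold, and G. Segev. Finding collisions in interactive protocols. *SIAM J. Comput.* 44(1), 2015.

[17] J. Holmgren, A. Lombardi, and R. D. Rothblum. Fiat-Shamir via list-recoverable codes. STOC 2021.

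[18] C.-Y. Hsiao and L. Reyzin. Finding collisions on a public road, or do secure hash functions need secret coins? CRYPTO 2004.

[19] R. Impagliazzo and S. Rudich. Limits on the provable consequences of one-way permutations. STOC 1989.

[20] A. Jain and Z. Jin. Non-interactive zero knowledge from sub-exponential DDH. EUROCRYPT 2021.

[21] T. Mour. Correlation intractability vs. one-wayness. Cryptology ePrint Archive 2021/057 (withdrawn).

[22] M. Naor. Bit commitment using pseudorandomness. *J. Cryptology* 4(2), 1991.

[23] C. Peikert and S. Shiehian. Noninteractive zero knowledge for NP from (plain) learning with errors. CRYPTO 2019.

[24] S. Raskhodnikova and A. Smith. Lipschitz extensions for node-private graph statistics and the generalized exponential mechanism. FOCS 2016.

[25] O. Reingold, L. Trevisan, and S. Vadhan. Notions of reducibility between cryptographic primitives. TCC 2004.

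[26] D. R. Simon. Finding collisions on a one-way street. EUROCRYPT 1998.
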